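\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,mathtools,mathrsfs}
\usepackage[margin=2.1cm]{geometry}
\usepackage[T1]{fontenc}
\usepackage[colorlinks=true,citecolor=blue]{hyperref}
\numberwithin{equation}{section}
\DeclarePairedDelimiter\abs\lvert\rvert
\DeclarePairedDelimiter\norm\lVert\rVert
\DeclareMathOperator\dvg{div}
\DeclareMathOperator\tr{tr}
\DeclareMathOperator\re{Re}
\newcommand\R{\mathbb{R}}
\newcommand\cC{\mathscr{C}}
\newcommand\cB{\mathcal{B}}
\newcommand\cD{\mathcal{D}}
\newcommand\cE{\mathcal{E}}
\newcommand\cL{\mathcal{L}}
\newcommand\cN{\mathcal{N}}
\newcommand\cR{\mathcal{R}}
\newcommand\cT{\mathcal{T}}
\newcommand\bH{\mathbb{H}}
\newcommand\bE{\mathbb{E}}
\newcommand\eps{\varepsilon}
\newcommand\dpt{\partial_t}
\newcommand\ov{\overline}
\newtheorem{theo}{Theorem}[section]
\newtheorem{lemm}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\theoremstyle{definition}
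\newtheorem{rema}[theo]{Remark}

\begin{document}

\title[The compressible two-fluid model with arbitrary viscosities]{Sharp local theory and global solutions for the compressible two-fluid model with arbitrary viscosities}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider two immiscible compressible fluids with density-dependent viscosities in $\R^d$, $d\geqslant2$. The interface is of class $\cC^{1+\alpha}$ and the density is $\alpha$-H\"older continuous on either side of it. At this regularity, well-posedness was known only when the shear viscosity has a small jump. We remove this restriction, as well as the compatibility condition on the initial stress. For data of finite energy, a solution with a piecewise $\cC^{1+\alpha}$ flow exists if and only if the initial momentum belongs to $\cC^{\alpha-1}$. This solution is unique, and it persists as long as $\nabla u\in L^1_tL^\infty_x$. Near a stable equilibrium it is global, whatever the contrast between the two fluids, and the interface converges to a limit shape. Only the energy has to be small if $d\geqslant3$; for $d=2$ we also need a condition on the low frequencies.
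\end{abstract}

\maketitle

\section{Introduction and main results}

\subsection{Presentation of the model}
Two immiscible barotropic viscous fluids that fill $\R^d$, $d\geqslant2$, and share a velocity $u$ obey the system
\begin{equation}\label{NS}
\begin{cases}
\dpt c+u\cdot\nabla c=0,\\
\dpt\rho+\dvg(\rho u)=0,\\
\dpt(\rho u)+\dvg(\rho u\otimes u)+\nabla P(\rho,c)=\dvg(\Sigma\nabla u),
\end{cases}
\qquad \Sigma Z:=\mu\,(Z+Z^T)+\lambda\,(\tr Z)I .
\end{equation}
Here $\rho>0$ is the density, $c\in\{0,1\}$ labels the phase, and $\mu=\mu(\rho,c)$, $\lambda=\lambda(\rho,c)$. We write $(\nabla u)_{ij}=\partial_ju^i$ and $(\dvg F)_i=\partial_jF_{ij}$. Our only standing assumption on the constitutive laws is
\begin{equation}\label{laws}
P(\cdot,c),\ \mu(\cdot,c),\ \lambda(\cdot,c)\in \cC^{1,1}_{\rm loc}(0,\infty),\qquad \mu>0,\qquad 2\mu+d\lambda\geqslant0 .
\end{equation}
We fix a constant $\widetilde P$ and set $q:=P(\rho,c)-\widetilde P$.

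\subsubsection{Piecewise regularity}
Let $\alpha\in(0,1)$, and let $D_0$ be a bounded open set of class $\cC^{1+\alpha}$, with boundary $\mathcal C_0$. The two phases are $D_0$ and $\R^d\setminus\ov{D_0}$. We denote by $\norm{\cdot}_p$ the norm of $L^p(\R^d)$. A norm with several arguments is the sum of their norms. For $0<\theta\leqslant\alpha$ and $h>0$, let
\[
[g]_\theta:=\sup\Big\{\frac{\abs{g(x)-g(y)}}{\abs{x-y}^\theta}\colon x\neq y\text{ in the same phase}\Big\},\qquad \norm{g}_{\theta,h}:=\norm g_\infty+h^\theta[g]_\theta .
\]
The space $\cC^\theta_{pw}$ is normed by $\norm{\cdot}_{\theta,1}$. All these norms are submultiplicative, and for $h\leqslant h'$,
\begin{equation}\label{scales}
\norm g_{\theta,h}\leqslant\norm g_{\theta,h'}\leqslant(h'/h)^\theta\norm g_{\theta,h},\qquad\norm g_{\theta,h}\leqslant3\norm g_{\alpha,h}.
\end{equation}
We also use the Besov space $\cC^{\alpha-1}=B^{\alpha-1}_{\infty,\infty}(\R^d)$, with the norm
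\[
\norm m_{\cC^{\alpha-1}}:=\sup_{0<h\leqslant1}h^{1-\alpha}\norm{e^{h^2\Delta}m}_\infty .
\]
It contains $L^p$ for every $p\geqslant d/(1-\alpha)$. The initial data always satisfy
\begin{equation}\label{data}
c_0=\mathbf 1_{D_0^c},\qquad\rho_0\in\cC^\alpha_{pw},\qquad\inf\rho_0>0,\qquad P(\rho_0,c_0)-\widetilde P\in L^2,\qquad u_0\in L^2 .
\end{equation}

\subsubsection{Notion of solution}
A \emph{solution} on $[0,T]$ is a distributional solution of \eqref{NS} with data $(c_0,\rho_0,u_0)$ such that $\rho$ and $1/\rho$ are bounded and
\begin{equation}\label{class}
u\in\cC([0,T];L^2)\cap L^2(0,T;H^1),\qquad\nabla u\in L^1(0,T;L^\infty).
\end{equation}
Such a velocity has a bi-Lipschitz flow $X$, and we write $\ov g(t,y):=g(t,X(t,y))$. We call the solution \emph{regular} if
\[
\sup_{0\leqslant t\leqslant T}[\nabla X(t)]_\alpha<\infty .
\]
In that case the interface $\mathcal C(t)=X(t,\mathcal C_0)$ is of class $\cC^{1+\alpha}$ and $\rho(t)$ is $\alpha$-H\"older continuous on either side of it, uniformly for $t\leqslant T$.

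\subsection{Review of known results}
For smoother interfaces and data, \eqref{NS} can be treated as a classical transmission problem, and the two viscosities need not be close. Tani \cite{Tani} obtained local solutions with a $\cC^{2+\alpha}$ interface. Kubo, Shibata and Soga \cite{KSS} used maximal regularity, with a piecewise $W^{1,r}$ density. Small global solutions are known in compact domains (see \cite{Soga}) and for horizontal layers \cite{JTW}. At the other end of the scale, when both phases have the same constant viscosities, there are global weak solutions \cite{VWY}, and Vasseur and Zatorska \cite{VZ} have proved the stability of measurable equilibria on finite time intervals. These solutions carry no information on the regularity of the interface.

The intermediate regularity considered here goes back to Hoff \cite{Hoff95,Hoff02}. For one fluid with constant viscosities, it was developed by Danchin, Fanelli and Paicu \cite{DFP} and by Liao and Zodji \cite{LZo}. Fanelli and Mart\'inez-Martini \cite{FM} have recently added heat conduction.

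The works closest to ours are those of Zodji. In \cite{Z1}, local well-posedness of \eqref{NS} is proved for $d\in\{2,3\}$, $\lambda\geqslant0$ and $u_0\in H^1$, under two further conditions. The divergence of the initial stress must lie in $L^2$. Moreover $\mu(\rho_0,c_0)$ must be close to a constant in $\cC^\alpha_{pw}$, with a threshold that depends on $\mathcal C_0$. Global solutions for one fluid in the plane, with almost constant $\mu$, are built in \cite{Z2}. Global solutions of \eqref{NS} in $\R^3$ are built in \cite{Z3}. There the velocity is small in $H^1$, and the momentum and the pressure fluctuation are small in $L^2\cap L^{p_0}$ for some $p_0<6/5$. In addition, either $\mu$ is uniformly close to a constant, or its jump is small and the laws satisfy a structural relation. A small viscosity contrast is also assumed for planar incompressible flows in \cite{GG}. For those flows, Liao and Zimmermann \cite{LZi} allow a large contrast, with small data and $W^{2,2+\epsilon}$ interfaces, by a two-dimensional argument.

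\subsection{Main results}
Our first result identifies the initial velocities for which the problem has a regular solution.

\begin{theo}\label{thloc}
Let $d\geqslant2$ and $\alpha\in(0,1)$, and assume \eqref{laws} and \eqref{data}. System \eqref{NS} has a regular solution on some time interval if and only if
\begin{equation}\label{iff}
\rho_0u_0\in\cC^{\alpha-1}.
\end{equation}
In that case there is a maximal regular solution, defined on an interval $[0,T^*)$. Every solution in the class \eqref{class} coincides with it on their common interval. For all $T<T^*$,
\begin{equation}\label{smoothing}
\sup_{0<t\leqslant T}\Big(t^{\frac{1-\alpha}2}\norm{u(t)}_\infty+t^{1-\frac\alpha2}\norm{\nabla u(t)}_\infty+t\,[\nabla\ov u(t)]_\alpha\Big)<\infty .
\end{equation}
\end{theo}

\begin{theo}[Blow-up criterion]\label{thbkm}
If $T^*<\infty$, then $\int_0^{T^*}\norm{\nabla u(t)}_\infty\,dt=\infty$.
\end{theo}

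To state the global result, let $\Delta_j$ be the Fourier multiplier with symbol $\mathbf 1_{2^{j-1}<\abs\xi\leqslant2^j}$, and set
\[
\norm g_\cB:=\norm g_2+\sum_{j\leqslant0}2^{j(\frac d2-1)}\norm{\Delta_jg}_2 .
\]
For $d\geqslant3$ this is equivalent to the $L^2$ norm. For $d=2$, $\cB$ contains $L^2\cap L^p$ for every $p\in[1,2)$.

\begin{theo}\label{thglob}
Let $d\geqslant2$ and $\alpha\in(0,1)$, and assume \eqref{laws} and \eqref{data}. Suppose that $\widetilde\rho(0),\widetilde\rho(1)>0$ satisfy
\[
P(\widetilde\rho(c),c)=\widetilde P,\qquad\partial_\rho P(\widetilde\rho(c),c)>0\qquad(c=0,1).
\]
For every $N>0$ there is $e_*>0$, depending only on $N$, $D_0$, $\alpha$, the equilibrium and the laws, with the following property. If
\[
\norm{\rho_0}_{\alpha,1}+\norm{\rho_0u_0}_{\cC^{\alpha-1}}\leqslant N\qquad\text{and}\qquad\norm{\rho_0-\widetilde\rho(c_0),\,u_0}_\cB\leqslant e_*,
\]
then $T^*=\infty$ and
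\[
\int_0^\infty\norm{\nabla u}_\infty\,dt+\int_1^\infty[\nabla\ov u]_\alpha\,dt<\infty .
\]
As $t\to\infty$, we have $\norm{u(t)}_\infty\to0$ and $\ov\rho(t)\to\widetilde\rho(c_0)$ in $\cC^\alpha_{pw}$, and $\nabla X(t)$ converges in $\cC^\alpha_{pw}$. In particular, up to translations, $\mathcal C(t)$ converges in $\cC^{1+\alpha}$ to an embedded hypersurface.
\end{theo}

\begin{rema}
The velocities admitted in \cite{Z1} lie in $H^1\cap\dot W^{1,6}\subset L^\infty$, so they satisfy \eqref{iff}. So does every $u_0\in H^1$ if $d=2$, or if $d=3$ and $\alpha\leqslant1/2$. If $d=3$ and $\alpha>1/2$, a velocity with a singularity $\abs{x-x_0}^{-s}e_1$, $1-\alpha<s<1/2$, belongs to $H^1$ and violates \eqref{iff}. Theorem \ref{thloc} with exponent $1-s$ then gives a solution, whose flow is unbounded in piecewise $\cC^{1+\alpha}$ on every time interval $[0,T]$. The blow-up criterion of \cite{Z1} involves the geometry of the interface and the size of the viscosity jump. Theorem \ref{thbkm} involves neither. It has the form known for smooth flows with constant viscosities \cite{HX}.
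\end{rema}

\begin{rema}
Compared with \cite{Z3}, Theorem \ref{thglob} holds in every dimension and imposes no relation between the two fluids. For $d=3$ it needs neither $H^1$ regularity nor extra decay at infinity.

We have not removed the low-frequency condition for $d=2$. Some condition is needed for $\nabla u$ to lie in $L^1(0,\infty;L^\infty)$, already for the heat equation: take the $L^2$ velocity whose vorticity has Fourier transform $\abs{\log\abs\xi}^{-1}\mathbf 1_{\abs\xi<1/2}$. We do not know whether it is needed for global existence; in the one-fluid setting of \cite{Z2} it is not. We do not treat vacuum, and we do not reprove the bounds of \cite{Z1,Z3} on the second material derivative of $u$.
\end{rema}

\begin{rema}
In \cite{Z1,Z3} the viscous operator is compared with one that has no jump of $\mu$, and this is where smallness enters. We invert the transmission operator itself. The Schauder estimate we need is of a known type \cite{LN,Dong,Zhuge,CDX}. We prove it in Appendix \ref{app} because we need it uniformly in a complex parameter that joins the Lam\'e system to the Stokes system. We pass to the evolution problem by localising the resolvent in the spirit of Stewart \cite{Stewart}, and by freezing the coefficients in time as in the theory of Sobolevskii and Tanabe \cite{Tanabe}. The Lagrangian fixed point and the $L^2$ uniqueness argument follow \cite{Dan14,DFP,Z1}.

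The global argument uses the frequency splitting of \cite{Dan00} and an energy functional of the type introduced in \cite{Hoff95}. Its main point is that the bounded phase, although it is a large perturbation of the exterior fluid, acts on the frequencies $\abs\xi\leqslant\delta$ as a source of size $O(\delta)$.
\end{rema}

\subsection*{Outline of the paper}
Section \ref{seclag} introduces Lagrangian coordinates, and Section \ref{seclin} deals with the linearised equation. Theorems \ref{thloc} and \ref{thbkm} are proved in Section \ref{secnl}, and Theorem \ref{thglob} in Section \ref{secglob}. Appendix \ref{app} contains the stationary H\"older estimates.

\section{The system in Lagrangian coordinates}\label{seclag}

Let $X$ be an orientation-preserving bi-Lipschitz homeomorphism of $\R^d$, and let $\mu,\lambda$ be measurable functions. With $\Sigma$ as in \eqref{NS}, put
\begin{equation}\label{defA}
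G:=\nabla X,\qquad J:=\det G,\qquad B:=JG^{-T},\qquad AZ:=\big(\Sigma(ZG^{-1})\big)B .
\end{equation}
We say that $(X,\mu,\lambda)$ is \emph{$K$-admissible} if $X$ and $X^{-1}$ are $K$-Lipschitz, $K^{-1}\leqslant\mu\leqslant K$, $\abs\lambda\leqslant K$ and $2\mu+d\lambda\geqslant0$. The tensor $A$ is then symmetric. Denoting complex conjugation by a star, we have
\begin{equation}\label{korn}
\int A\nabla w:\nabla w^*\geqslant c(K)\norm{\nabla w}_2^2\qquad\text{whenever }\nabla w\in L^2 .
\end{equation}
Indeed, a change of variables reduces this to $X=\mathrm{id}$. The integrand is then at least $2\mu\abs{\mathbb D^0w}^2$, where $\mathbb D^0w$ is the trace-free symmetric part of $\nabla w$, and $2\norm{\mathbb D^0w}_2^2=\norm{\nabla w}_2^2+(1-\frac2d)\norm{\dvg w}_2^2$.

For a solution of \eqref{NS} with flow $X$, the first two equations say that $\ov c=c_0$ and $\ov\rho=\rho_0/J$. Changing variables in the weak form of the third (see \cite{Dan14} or \cite[Section 2]{Z1}) gives
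\begin{equation}\label{lag}
\rho_0\dpt\ov u=\dvg(A\nabla\ov u-\ov qB),\qquad X(t)=X_0+\int_0^t\ov u\,ds,
\end{equation}
with $X_0=\mathrm{id}$ and with $\mu,\lambda,P$ evaluated at $(\rho_0/J,c_0)$. In each phase, $A$ and $\ov qB$ are $\cC^{1,1}_{\rm loc}$ functions of $(\rho_0,G)$.

A \emph{solution of \eqref{lag}} is a field $\ov u$ with the regularity \eqref{class} for which the maps $X(t)$ are uniformly bi-Lipschitz. For $X_0=\mathrm{id}$, these are in one-to-one correspondence with the solutions of \eqref{NS}. We allow other maps $X_0$ so that the equation can be restarted at any time without changing $\rho_0$ or $D_0$.

The time-integrated form of \eqref{lag} will be used repeatedly.

\begin{lemm}\label{lemint}
Consider a regular solution on $[t_1,t]$, and let $\eta\geqslant\int_{t_1}^t(1+\norm{\nabla\ov u}_\infty)\,ds$. Then
\begin{equation}\label{integrated}
\rho_0\big(\ov u(t)-\ov u(t_1)\big)=\dvg\big(A(t_1)(G(t)-G(t_1))+\Theta\big),
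\end{equation}
where
\[
\norm\Theta_\infty\leqslant C\eta,\qquad[\Theta]_\alpha\leqslant C\eta\Big(1+\sup_{[t_1,t]}[G]_\alpha\Big).
\]
The constant $C$ depends only on the laws, on $\rho_0$ and on the bi-Lipschitz constant of $X$.
\end{lemm}

\begin{proof}
Let $A'(s)=A(s)-A(t_1)$ and $\Theta=\int_{t_1}^t(A'\partial_sG-\ov qB)\,ds$. Only the H\"older bound on the first term needs a proof. Take $y,y'$ in the same phase and write $\delta g=g(y)-g(y')$. Integrating by parts in time,
\[
\delta\int_{t_1}^tA'\partial_sG\,ds=\int_{t_1}^t(\delta A')\,\partial_sG(y)\,ds+A'(t,y')\,\delta G(t)-\int_{t_1}^t\partial_sA(y')\,\delta G\,ds .
\]
We conclude with the bounds $\abs{\partial_sA}+\abs{\partial_sG}\leqslant C\norm{\nabla\ov u}_\infty$ and $[A]_\alpha\leqslant C(1+[G]_\alpha)$.
\end{proof}

\section{Study of the linearised system}\label{seclin}

\subsection{Statement of the result}
From now on $\beta:=\alpha/2$, and
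\[
\langle w\rangle_h:=h^{-1}\norm w_\infty+\norm{\nabla w}_{\alpha,h}.
\]
Note that $\langle w\rangle_{h'}\leqslant(h'/h)^\alpha\langle w\rangle_h$ for $h\leqslant h'$. We study the problem
\begin{equation}\label{lin}
\rho_0\dpt w-\dvg(A(t)\nabla w)=\dvg Q(t),\qquad w(0)=w_0 .
\end{equation}
We use freely the $L^2$ variational theory of such equations: existence, uniqueness, energy identities and, for autonomous coefficients, the analytic semigroup and Duhamel's formula \cite{Tanabe}. All our H\"older norms are convex and lower semicontinuous on $L^2$. Minkowski's inequality therefore applies to them for any integral that converges in $L^2$.

\begin{theo}\label{thlin}
Let $T\leqslant1$ and $K^{-1}\leqslant\rho_0\leqslant K$. For $t\in[0,T]$, let $A(t)$ come from a $K$-admissible triple with $\norm{G,\mu,\lambda}_{\alpha,\sqrt T}\leqslant K$, and let $Q(t)$ be bounded in $L^2$. Assume that
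\begin{equation}\label{timereg}
\norm{A(t)-A(s),\,Q(t)-Q(s)}_{\beta,\sqrt t}\leqslant R\,t^{\frac\alpha2-1}(t-s)\qquad(0\leqslant s<t\leqslant T).
\end{equation}
There is $C=C(K,D_0,\alpha)$ such that, if $CRT^{\alpha/2}\leqslant1$ and $w_0\in L^2$, the solution of \eqref{lin} satisfies
\begin{equation}\label{linest}
\sup_{0<t\leqslant T}t^{1-\frac\alpha2}\langle w(t)\rangle_{\sqrt t}\leqslant C\Big(\norm{\rho_0w_0}_{\cC^{\alpha-1}}+RT+T^{1-\frac\alpha2}\sup_{[0,T]}\norm{Q}_{\alpha,\sqrt T}\Big).
\end{equation}
\end{theo}

\subsection{Proof of Theorem \ref{thlin}}

\subsubsection{Resolvent estimates}
For a time-independent tensor $A$, let $\cR(z):=(z\rho_0-\dvg A\nabla)^{-1}\colon H^{-1}\to H^1$.

\begin{lemm}\label{lemres}
Let $\abs z\geqslant1$, $\abs{\arg z}\leqslant3\pi/4$, $h=\abs z^{-1/2}$ and $0<\theta\leqslant\alpha$. Assume that $K^{-1}\leqslant\rho_0\leqslant K$, and that $A$ comes from a $K$-admissible triple with $\norm{G,\mu,\lambda}_{\theta,h}\leqslant K$. For $f,F\in L^2$, the field $w=\cR(z)(f+\dvg F)$ satisfies
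\begin{align}
h^{-1}\norm w_2+\norm{\nabla w}_2&\leqslant C\big(h\norm f_2+\norm F_2\big),\label{res2}\\
h^{-1}\norm w_\infty+\norm{\nabla w}_{\theta,h}&\leqslant C\big(h\norm f_\infty+\norm F_{\theta,h}\big),\label{resH}
\end{align}
with $C=C(K,D_0,\theta)$. If $\theta=\alpha$ and $m\in L^2$, then also
\begin{equation}\label{resm}
\langle\cR(z)m\rangle_h\leqslant Ch^\alpha\norm m_{\cC^{\alpha-1}}.
\end{equation}
\end{lemm}

\begin{proof}
By \eqref{korn},
\[
\Big|z\int\rho_0\abs w^2+\int A\nabla w:\nabla w^*\Big|\geqslant c\big(h^{-2}\norm w_2^2+\norm{\nabla w}_2^2\big).
\]
This gives the existence of $\cR(z)$ and \eqref{res2}. Next, test the equation with $\omega^2w^*$, where $\omega(x)=e^{-\nu\abs{x-x_0}/h}$, and apply the same inequality to $\omega w$. The commutators are bounded by $C\nu(h^{-2}\norm{\omega w}_2^2+\norm{\nabla(\omega w)}_2^2)$, so they are absorbed for a small $\nu=\nu(K)$. Hence
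\[
h^{-1}\norm{\omega w}_2+\norm{\omega\nabla w}_2\leqslant Ch^{d/2}\big(h\norm f_\infty+\norm F_\infty\big)
\]
uniformly in $x_0$. Lemma \ref{lemsch}, in its version without pressure, now gives \eqref{resH}. Finally, \eqref{resm} follows from \eqref{resH} and Lemma \ref{lembes}(i).
\end{proof}

\subsubsection{The semigroup}
Let $0<\tau\leqslant T$, and let $A$ be one of the tensors $A(t)$. The solution at time $\tau$ of $\rho_0\dpt w=\dvg(A\nabla w)$, $\rho_0w(0)=m$, is $\cT(\tau)m$, where
\[
\cT(\tau)=\frac1{2\pi i}\int_{\Gamma}e^{\tau z}\cR(z)\,dz,\qquad\int_0^\tau\cT(s)\,ds=\frac1{2\pi i}\int_{\Gamma}e^{\tau z}\cR(z)\frac{dz}z,
\]
and $\Gamma=\{\tau^{-1}(2+se^{\pm2\pi i/3})\colon s\geqslant0\}$. On $\Gamma$ we have $h\leqslant\sqrt\tau$, so that $\langle\cdot\rangle_{\sqrt\tau}\leqslant(\tau\abs z)^{\alpha/2}\langle\cdot\rangle_h$. Lemma \ref{lemres} therefore gives
\begin{gather}
\norm{\nabla\cT(\tau)\dvg F}_2\leqslant C\tau^{-1}\norm F_2,\qquad\langle\cT(\tau)m\rangle_{\sqrt\tau}\leqslant C\tau^{\frac\alpha2-1}\norm m_{\cC^{\alpha-1}},\label{sg1}\\
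\Big\langle\int_0^\tau\cT(s)\dvg F\,ds\Big\rangle_{\sqrt\tau}\leqslant C\norm F_{\alpha,\sqrt\tau}.\label{sg2}
\end{gather}
Using \eqref{resH} with $\theta=\beta$ and with $\theta=\alpha$, we also find
\[
\norm{\cT(\tau)\dvg F}_\infty\leqslant C\tau^{-1/2}\norm F_{\beta,\sqrt\tau},\qquad\langle\cT(\tau)f\rangle_{\sqrt\tau}\leqslant C\tau^{-1/2}\norm f_\infty .
\]
Since $\cT(\tau)=\cT(\tau/2)\rho_0\cT(\tau/2)$, it follows that for $\tau\leqslant t\leqslant T$,
\begin{equation}\label{sg3}
\langle\cT(\tau)\dvg F\rangle_{\sqrt t}\leqslant C\,(t/\tau)^{\alpha/2}\,\tau^{-1}\norm F_{\beta,\sqrt t}.
\end{equation}
Only the exponent $\beta<\alpha$ appears on the right-hand side. This is what allows us to reach the endpoint space \eqref{iff}.

\subsubsection{Freezing the coefficients}
Let $\cT_t$ be the semigroup associated with $A(t)$. Duhamel's formula on $[0,t]$ reads $w=w^0+\mathcal K\nabla w$, where
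\begin{align*}
w^0(t)&=\cT_t(t)(\rho_0w_0)+\int_0^t\cT_t(s)\dvg Q(t)\,ds+\int_0^t\cT_t(t-s)\dvg\big(Q(s)-Q(t)\big)\,ds,\\
\mathcal KZ(t)&=\int_0^t\cT_t(t-s)\dvg\big((A(s)-A(t))Z(s)\big)\,ds .
\end{align*}
By \eqref{sg1}--\eqref{sg3} and \eqref{timereg}, $w^0$ satisfies \eqref{linest}.

Next, \eqref{timereg} implies $\norm{A(t)-A(s)}_\infty\leqslant R(t-s)^{\alpha/2}$. By \eqref{sg1} and Young's inequality, $\nabla\mathcal K$ has norm at most $CRT^{\alpha/2}\leqslant1/2$ on $L^2((0,T)\times\R^d)$. Hence $\nabla w=\sum_{k\geqslant0}(\nabla\mathcal K)^k\nabla w^0$.

Finally, suppose that $\norm{Z(s)}_{\alpha,\sqrt s}\leqslant s^{\alpha/2-1}$ for all $s$. Then \eqref{scales}, \eqref{timereg} and \eqref{sg3} give
\[
\langle\mathcal KZ(t)\rangle_{\sqrt t}\leqslant CRt^{\frac\alpha2-1}\int_0^t\Big(\frac t{t-s}\Big)^{\frac\alpha2}\Big(\frac ts\Big)^{\frac\beta2}s^{\frac\alpha2-1}\,ds\leqslant CRT^{\frac\alpha2}\,t^{\frac\alpha2-1}.
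\]
The series therefore also converges in this weighted norm. This proves \eqref{linest} for almost every $t$, hence for every $t$ because $w\in\cC([0,T];L^2)$.\qed

\section{Study of the nonlinear system}\label{secnl}

\subsection{The fixed point}

\begin{prop}\label{proploc}
Let $X_0$ be orientation-preserving and $K$-bi-Lipschitz, with $G_0=\nabla X_0\in\cC^\alpha_{pw}$. Assume that $q_0:=P(\rho_0/\det G_0,c_0)-\widetilde P$ and $w_0$ belong to $L^2$, and that
\[
E_0:=\norm{\rho_0w_0}_{\cC^{\alpha-1}}+\norm{q_0}_{\alpha,1}<\infty .
\]
There are $c_*,C>0$, depending only on $K$, $D_0$, $\alpha$, the laws and a bound for $\norm{\rho_0,1/\rho_0}_{\alpha,1}$, such that \eqref{lag} has a solution with $\ov u(0)=w_0$ on $[0,T]$, where
\[
T=c_*\big(1+E_0+[G_0]_\alpha\big)^{-2/\alpha}.
\]
It satisfies
\begin{equation}\label{locest}
\langle\ov u(t)\rangle_{\sqrt t}\leqslant CE_0\,t^{\frac\alpha2-1},\qquad\norm{G(t)-G_0}_{\alpha,1}\leqslant CE_0 .
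\end{equation}
Any solution of \eqref{lag} with the same data coincides with it on their common interval.
\end{prop}

\begin{proof}
Let $R=C_1E_0$ and $R'=C_2E_0$. We shall choose $C_1\geqslant1$, then $C_2$, and finally $c_*$. For $v\in L^2(0,T;H^1)$, put $M_v(t)=\int_0^t\nabla v\,ds$. Let $\mathcal Z$ be the closed, nonempty subset of $L^2(0,T;H^1)$ defined by
\[
\norm{\nabla v(t)}_{\alpha,\sqrt t}\leqslant R\,t^{\frac\alpha2-1}\ \text{ for a.e. }t,\qquad[M_v(t)]_\alpha\leqslant R'\ \text{ for all }t .
\]
For $v\in\mathcal Z$, let $A$ and $Q=-\ov qB$ be the coefficients associated with $X_0+\int_0^tv\,ds$. Let $w=\Phi(v)$ be the solution of \eqref{lin}.

We have $\norm{M_v(t)}_{\alpha,\sqrt t}\leqslant C(R+R')t^{\alpha/2}$ and $\norm{M_v(t)}_{\alpha,\sqrt T}\leqslant C(R+R')T^{\alpha/2}$. If $c_*$ is small, the last quantity is at most $1/(2K)$, and $T^{\alpha/2}[G_0]_\alpha\leqslant1$. The coefficients are then admissible and bounded in $\norm{\cdot}_{\alpha,\sqrt T}$, with constants independent of $C_1$ and $C_2$. In the rest of the proof, $C$ does not depend on $C_1$ or $C_2$.

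\smallskip\noindent\textbf{Step 1: the bound on $\nabla w$.}
The derivatives $\dpt A$ and $\dpt Q$ are linear in $\nabla v$, with coefficients bounded in $\norm{\cdot}_{\alpha,\sqrt T}$. Hence
\[
\norm{A(t)-A(s),\,Q(t)-Q(s)}_{\beta,\sqrt t}\leqslant CR\int_s^t(t/\sigma)^{\frac\beta2}\sigma^{\frac\alpha2-1}\,d\sigma\leqslant CR\,t^{\frac\alpha2-1}(t-s).
\]
Moreover, $Q$ is bounded in $L^2$, and $\norm{Q}_{\alpha,\sqrt T}\leqslant CE_0+C(R+R')T^{\alpha/2}$. Theorem \ref{thlin} gives
\begin{equation}\label{step1}
t^{1-\frac\alpha2}\langle w(t)\rangle_{\sqrt t}\leqslant CE_0+C(R+R')T\leqslant R,
\end{equation}
provided that $C_1$ is large and $c_*$ is small.

\smallskip\noindent\textbf{Step 2: the bound on $M_w$.}
The bound $[\nabla w(t)]_\alpha\leqslant R/t$ is not integrable, so we use the equation. The field $\psi=\int_0^tw\,ds$ satisfies
\[
t^{-1}\rho_0\psi-\dvg(A(0)\nabla\psi)=\rho_0\big(t^{-1}\psi-w(t)\big)+\rho_0w_0+\dvg\Theta,\qquad\Theta=\int_0^t\big((A-A(0))\nabla w+Q\big)\,ds .
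\]
For $s\leqslant t$ we have $\norm{A(s)-A(0)}_\infty\leqslant CRs^{\alpha/2}$ and $\norm{A(s)-A(0)}_{\alpha,\sqrt t}\leqslant C(R+R')t^{\alpha/2}$. With \eqref{step1}, this gives
\[
\norm{(A(s)-A(0))\nabla w(s)}_{\alpha,\sqrt t}\leqslant CR(R+R')\,t^{\frac\alpha2}s^{\frac\alpha2-1}.
\]
Hence $\norm\Theta_{\alpha,\sqrt t}\leqslant CRt^{\alpha/2}$ if $c_*$ is small. Also $\norm{t^{-1}\psi-w(t)}_\infty\leqslant CRt^{(\alpha-1)/2}$. Lemma \ref{lemres} with $z=1/t$ yields $[M_w(t)]_\alpha=[\nabla\psi]_\alpha\leqslant CR$. This is at most $R'$ if $C_2$ is large. Thus $\Phi$ maps $\mathcal Z$ into itself.

\smallskip\noindent\textbf{Step 3: contraction and uniqueness.}
Let $w_i=\Phi(v_i)$, $i=1,2$, and let $\delta$ denote differences. Then
\[
\rho_0\dpt\delta w-\dvg(A_1\nabla\delta w)=\dvg(\delta A\,\nabla w_2+\delta Q),\qquad\abs{\delta A}+\abs{\delta Q}\leqslant C\abs{\delta M}.
\]
Since $\norm{\delta M(s)}_2^2\leqslant s\int_0^s\norm{\nabla\delta v}_2^2$, the energy estimate gives
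\begin{equation}\label{contr}
\norm{\delta w(t)}_2^2+\int_0^t\norm{\nabla\delta w}_2^2\,ds\leqslant C\int_0^t\big(s+R^2s^{\alpha-1}\big)\int_0^s\norm{\nabla\delta v}_2^2\,d\sigma\,ds .
\end{equation}
So $\Phi$ is a contraction if $c_*$ is small. Its fixed point solves \eqref{lag} and satisfies \eqref{locest}.

The proof of \eqref{contr} uses the pointwise bound on $\nabla w_2$ only. The inequality thus remains true, with another constant, when $v_2=w_2$ is the fixed point and $v_1=w_1$ is any solution of \eqref{lag}. Gr\"onwall's lemma gives uniqueness.
\end{proof}

\subsection{Proof of Theorem \ref{thloc}}
Proposition \ref{proploc} with $X_0=\mathrm{id}$ shows that \eqref{iff} is sufficient.

Conversely, consider a regular solution on $[0,T]$. By Lemma \ref{lemint}, $\rho_0(\ov u(t)-u_0)$ is the divergence of a field that is bounded in $\cC^\alpha_{pw}$, uniformly in $t$. It also belongs to $L^2$. By Lemma \ref{lembes}(ii), it is therefore bounded in $\cC^{\alpha-1}$. Now \eqref{class} implies that $\ov u(t)\in L^\infty$ for almost every $t$. This proves \eqref{iff}, and also
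\begin{equation}\label{mom}
\sup_{0\leqslant t\leqslant T}\norm{\rho_0\ov u(t)}_{\cC^{\alpha-1}}<\infty .
\end{equation}
Proposition \ref{proploc} can thus be applied from every time $t\in[0,T]$, with a uniform lifespan and uniform bounds. This gives uniqueness on $[0,T]$, the estimate \eqref{smoothing}, and an extension beyond $T$. The existence of a maximal regular solution follows.\qed

\subsection{Proof of Theorem \ref{thbkm}}
Suppose that $T^*<\infty$ and $\int_0^{T^*}\norm{\nabla u}_\infty\,dt<\infty$. The maps $X(t)$, $t<T^*$, are then uniformly bi-Lipschitz. By \eqref{mom}, the quantity
\[
\mathfrak m(t):=1+\sup_{s\leqslant t}\big(\norm{\rho_0\ov u(s)}_{\cC^{\alpha-1}}+[G(s)]_\alpha\big)
\]
is finite for $t<T^*$. It suffices to show that it is bounded, because Proposition \ref{proploc} then extends the solution beyond $T^*$.

Apply that proposition from the time $t-c\,\mathfrak m(t)^{-2/\alpha}$, with $c$ small. We obtain
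\begin{equation}\label{gradm}
\norm{\nabla\ov u(t)}_\infty\leqslant C\,\mathfrak m(t)^{2/\alpha}\qquad(T^*/2\leqslant t<T^*).
\end{equation}
Fix $t_1\geqslant T^*/2$ such that $\eta:=\int_{t_1}^{T^*}(1+\norm{\nabla\ov u}_\infty)\,dt\leqslant1$. Below, $C'$ may depend on $t_1$ but $C$ does not, and neither depends on $t\in(t_1,T^*)$.

\smallskip\noindent\textbf{Step 1: the momentum.}
By \eqref{lag}, $g:=\rho_0(\ov u(t)-\ov u(t_1))$ is the divergence of a field bounded by $C\eta$. Hence $\norm{e^{h^2\Delta}g}_\infty\leqslant C\eta/h$. We also have $e^{h^2\Delta}\rho_0\geqslant\inf\rho_0$ and
\[
\abs{\ov u\,e^{h^2\Delta}\rho_0-e^{h^2\Delta}(\rho_0\ov u)}\leqslant Ch\norm{\nabla\ov u}_\infty .
\]
Therefore
\begin{equation}\label{uinf}
\norm{\ov u(t)}_\infty\leqslant C'+C\eta/h+Ch\norm{\nabla\ov u(t)}_\infty\qquad(h>0).
\end{equation}
Taking $h=\sqrt\eta\,\mathfrak m(t)^{-1/\alpha}$ and using \eqref{gradm}, we get $\norm g_\infty\leqslant C'+C\sqrt\eta\,\mathfrak m(t)^{1/\alpha}$. Interpolating between the two bounds on $e^{h^2\Delta}g$,
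\begin{equation}\label{gbound}
\norm g_{\cC^{\alpha-1}}\leqslant C\eta^{1-\alpha}\norm g_\infty^\alpha\leqslant C'+C\sqrt\eta\,\mathfrak m(t).
\end{equation}

\smallskip\noindent\textbf{Step 2: the flow.}
Let $\psi=X(t)-X(t_1)$. By \eqref{uinf} with $h=1$, $\norm\psi_\infty\leqslant C'$. Choose $h\leqslant1$, depending on $t_1$, such that $h^\alpha[G(t_1)]_\alpha\leqslant1$. By \eqref{integrated},
\[
h^{-2}\rho_0\psi-\dvg(A(t_1)\nabla\psi)=h^{-2}\rho_0\psi-g+\dvg\Theta .
\]
With this choice of $h$, the constant of Lemma \ref{lemres} does not depend on $t_1$. Together with Lemma \ref{lemint} and \eqref{gbound}, it gives
\[
[\nabla\psi]_\alpha\leqslant C'+C\norm g_{\cC^{\alpha-1}}+C[\Theta]_\alpha\leqslant C'+C\sqrt\eta\,\mathfrak m(t).
\]
Since $\mathfrak m$ is nondecreasing, the two steps give $\mathfrak m(t)\leqslant C'+C\sqrt\eta\,\mathfrak m(t)$. If $t_1$ is close enough to $T^*$, then $C\sqrt\eta\leqslant1/2$ and $\mathfrak m$ is bounded.\qed

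\section{Global solutions}\label{secglob}

\subsection{Preliminaries}
Changing the units of mass and time, we assume that $\widetilde\rho(1)=\partial_\rho P(1,1)=1$. We write $U=(q,u)$, $\kappa=\rho\,\partial_\rho P$ and $\dot g=\dpt g+u\cdot\nabla g$, so that
\[
\dot q+\kappa\dvg u=0 .
\]
We shall choose, in this order, a small frequency $\delta$, a large number $L$, a small number $\eps_0$, and $e_*$. We put $\eps=L\eps_0$. Constants may depend on $N$, $D_0$, $\alpha$, the equilibrium and the laws. They do not depend on $L$, $\eps_0$ or time. Until $\delta$ is fixed, they do not depend on $\delta$.

The data are bounded at the level $\alpha$ and small in $L^2$. By interpolation, they are small at the level $\beta=\alpha/2$. Thus, if $e_*$ is small enough,
\[
\norm{\rho_0-\widetilde\rho(c_0)}_{\beta,1}+\norm{\rho_0u_0}_{\cC^{\beta-1}}+\norm{U(0)}_\cB\leqslant\eps_0 .
\]
For the last term we used that $q(0)-(\rho_0-\widetilde\rho(c_0))$ is $O(e_*)$ in $L^1\cap L^2$.

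To treat both levels at once, we set, for $h\leqslant1$,
\[
\norm g_{\bH_h}:=\norm g_{\beta,h}+\eps_0\norm g_{\alpha,h},\qquad\norm g_{\bE_h}:=\norm g_2+\norm g_{\bH_h},\qquad\bH:=\bH_1,\qquad\bE:=\bE_1 .
\]
Uniformly in $\eps_0\leqslant1$, we have
\[
\norm{fg}_{\bH_h}\leqslant\norm f_{\bH_h}\norm g_\infty+\norm f_\infty\norm g_{\bH_h},\qquad\norm g_\bH\leqslant C\norm g_{W^{1,\infty}},\qquad\norm g_{\bE_h}\leqslant\norm g_\bE\leqslant h^{-\alpha}\norm g_{\bE_h}.
\]
Moreover, Lipschitz functions that vanish at $0$, possibly different in the two phases, act boundedly on these spaces.

Proposition \ref{proploc}, used with the exponents $\alpha$ and $\beta$, gives a time $T_1\leqslant1$, independent of $\eps_0$, such that
\begin{equation}\label{layer}
\norm{G(t)-I}_\bH+t^{\frac{1-\beta}2}\norm{\ov u(t)}_\infty+t^{1-\frac\beta2}\norm{\nabla\ov u(t)}_\infty\leqslant C\eps_0\qquad(0<t\leqslant T_1).
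\end{equation}
We take $T_1$ no larger than the lifespan that the proposition gives for the exponent $\beta$, when $K=2$ and $E_0+[G_0]_\beta\leqslant1$. Let $T\in[T_1,T^*)$, and make the \emph{bootstrap assumption}
\begin{equation}\label{boot}
\norm{G(t)-I}_\bH+\norm{\ov u(t)}_\infty\leqslant\eps\qquad(T_1/4\leqslant t\leqslant T),
\end{equation}
where $\eps\leqslant\delta^3$ is small. Restarting \eqref{lag} at time $t-T_1/4$, with the exponent $\beta$, we obtain
\begin{equation}\label{point}
\norm{\ov\rho(t)-\widetilde\rho(c_0),\,\ov q(t)}_\bH+\norm{\nabla\ov u(t)}_\infty\leqslant C\eps\qquad(T_1/2\leqslant t\leqslant T).
\end{equation}

The potential energy $e(\rho,c)=\int_{\widetilde\rho(c)}^\rho s^{-2}(P(s,c)-\widetilde P)\,ds$ is comparable to $q^2$ near the equilibrium. The energy identity
\[
\frac d{dt}\int\rho_0\big(\tfrac12\abs{\ov u}^2+e(\ov\rho,c_0)\big)+\int A\nabla\ov u:\nabla\ov u=0
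\]
therefore gives
\begin{equation}\label{energy}
\sup_{[0,T]}\norm U_2^2+\int_0^T\norm{\nabla u}_2^2\,dt\leqslant C\eps_0^2 .
\end{equation}
We can then choose $t_0\in[T_1/2,T_1]$ such that
\begin{equation}\label{t0}
\norm{\nabla u(t_0)}_2+\norm{u(t_0)}_\infty+\norm{\ov q(t_0)}_\bE+\norm{U(t_0)}_\cB\leqslant C\eps_0 .
\end{equation}
The last term needs an argument only if $d=2$. We use the momentum equation in conservative form, the identity $u=\rho u-(\rho-1)u$, and the equation
\[
\dpt q=-\dvg(u+qu)-(\kappa-1-q)\dvg u .
\]
Since $\rho-1$ and $\kappa-1$ are bounded in $L^2$, these show that $U(t_0)-U(0)$ is $O(\eps_0)$ in $L^1+\dvg(L^1+L^2)$. This controls the low frequencies in $\cB$.

From now on we work on $[t_0,T]$. There $A$ is symmetric and Lipschitz in time, and $\ov qB\in H^1(t_0,T;L^2)$. By the variational theory, $\dpt\ov u\in L^2(t_0,T;L^2)$, and the equation may be tested with the time derivative of the velocity.

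\subsection{Splitting of the solution}
Let $\Sigma_\infty$ be the constant tensor $\Sigma$ at $(\rho,c)=(1,1)$, and let $\cL U:=(\dvg u,\nabla q-\dvg\Sigma_\infty\nabla u)$. In Eulerian coordinates, $\dpt U+\cL U=\cN$, where
\[
\cN:=-u\cdot\nabla U-\big((\kappa-1)\dvg u,\ (\rho-1)\dot u\big)+\big(0,\ \dvg((\Sigma-\Sigma_\infty)\nabla u)\big).
\]
Here $u\cdot\nabla q$ means $\dvg(qu)-q\dvg u$. Let $\delta\leqslant1/4$ be a power of $2$, and let $S$ be the Fourier multiplier with symbol $\mathbf 1_{\abs\xi\leqslant\delta}$. We put
\[
V=(r,v):=SU,\qquad W=(p,w):=U-V .
\]
The low frequencies satisfy
\begin{equation}\label{low}
\dpt V+\cL V=S\cN .
\end{equation}
We subtract this from the equations for $U$ and pass to Lagrangian coordinates. With $b:=J/\ov\kappa$, the result is
\begin{equation}\label{high}
\begin{cases}
b\,\dpt\ov p+B:\nabla\ov w=J\ov H_0,\\
\rho_0\dpt\ov w-\dvg(A\nabla\ov w-\ov pB)=J\ov H_1+\dvg F,
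\end{cases}
\end{equation}
where, with $\mathsf M:=\operatorname{diag}(1/\kappa,\rho I)$,
\[
H=(H_0,H_1):=-(\mathsf M-I)\dpt V-\mathsf M\,(u\cdot\nabla)V-S\cN,\qquad F:=\ov{(\Sigma-\Sigma_\infty)\nabla v}\;B .
\]
We measure the low frequencies, their source and the high frequencies by
\[
\ell:=\sum_j2^{j(\frac d2+1)}\norm{\Delta_jV}_2,\qquad n:=\norm{S\cN}_\cB,\qquad\cD:=\norm{\nabla w}_2+\norm{\dot w}_2+\norm{\nabla p}_{H^{-1}}.
\]
By Bernstein's inequalities and \eqref{energy}, for every $k\geqslant0$,
\begin{equation}\label{bern}
\ell+\norm V_{H^k}\leqslant C_k\eps_0,\qquad\norm{\nabla^{k+1}V}_\infty\leqslant C_k\ell,\qquad\norm{\nabla^k\dpt V}_\infty\leqslant C_k(\ell+n).
\end{equation}
Let $\chi$ be the indicator function of $X(t,D_0)$, a set of bounded measure, and let $\Lambda:=\abs{\log\delta}^{1/2}$. Since the spectrum of $W$ lies in $\{\abs\xi\geqslant\delta\}$,
\begin{equation}\label{poinc}
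\norm W_2\leqslant C\delta^{-1}\cD,\qquad\norm{\chi W}_1\leqslant C\Lambda\cD .
\end{equation}
For the second inequality, the frequencies $\abs\xi>1$ are bounded in $L^2$ by $C\cD$. The others are bounded in $L^\infty$ by $C\cD\,(\int_{\delta<\abs\xi\leqslant1}\abs\xi^{-2}\,d\xi)^{1/2}$.

We have $\abs{\mathsf M-I}+\abs{\Sigma-\Sigma_\infty}\leqslant C(\chi+\abs q)$, and these two coefficients, composed with $X$, are bounded in $\bE$. Also $\norm{\ov u}_\bE\leqslant C\eps$. With \eqref{bern}, this gives, for $\mathbb X=L^2$ and for $\mathbb X=\bE$,
\begin{equation}\label{sources}
\norm F_{\mathbb X}\leqslant C\ell,\qquad\norm{J\ov H}_{\mathbb X}\leqslant C(\ell+n),\qquad\norm{\dpt F}_{\mathbb X}\leqslant C\big(\ell+n+\eps\norm{\nabla\ov w}_{\mathbb X}\big).
\end{equation}
In the last estimate, the terms where $\dpt$ falls on $\ov\Sigma$ or $B$ are bilinear in $\nabla\ov u=\nabla\ov w+\ov{\nabla v}\,G$ and $\ov{\nabla v}$, with coefficients bounded in $\bH$. For them we use $\norm{\ov{\nabla v}}_\bE\leqslant C\eps$ and $\norm{\ov{\nabla v}}_\bH\leqslant C\ell$.

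\subsection{Integrability in time of the weak norms}

\begin{lemm}\label{lemweak}
For a suitable $\delta$, and for $\eps$ small,
\[
\int_{t_0}^T\big(\ell+n+\norm W_2\big)\,dt\leqslant C\eps_0 .
\]
\end{lemm}

\begin{proof}
\textbf{Step 1: the source of the low frequencies.} We claim that
\begin{equation}\label{nest}
n\leqslant C\delta\,(\ell+\cD).
\end{equation}
Since $d\geqslant2$, Bernstein's inequalities give
\begin{equation}\label{gain}
\norm{Sg}_\cB+\norm{S\dvg g}_\cB\leqslant C\delta\norm g_1,\qquad\norm{S\dvg g}_\cB\leqslant C\delta\norm g_2 .
\end{equation}
We go through the terms of $\cN$. First, $\norm{(\Sigma-\Sigma_\infty)\nabla u}_2\leqslant C(\ell+\cD)$. Next,
\[
u\cdot\nabla U=\dvg(W\otimes u)-W\dvg u+w\cdot\nabla V+v\cdot\nabla V,
\]
and
\[
\norm{W\otimes u,\ W\dvg u,\ w\cdot\nabla V}_1\leqslant C\eps(\norm W_2+\cD)\leqslant C\cD .
\]
The other terms have the form $a(g_1+g_2)$, where $a$ is $\kappa-1$ or $\rho-1$. They come from the decompositions
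\[
\dvg u=\dvg w+\dvg v,\qquad\dot u=\big(\dot w+u\cdot\nabla v+(S\cN)_1\big)-(\cL V)_1,
\]
in which the index $1$ denotes the velocity component. Thus $\norm{g_1}_2\leqslant C(\cD+\ell+\norm{S\cN}_2)$, and $g_2$ is a combination of $\nabla V$ and $\nabla^2V$ with constant coefficients. In the exterior phase $a=a_+(q)$, where $a_+$ is Lipschitz on $\R$ and $a_+(0)=0$. Hence $\abs{a-a_+(r)}\leqslant C(\chi+\abs p)$ everywhere, and
\[
\norm{ag_1}_1+\norm{(a-a_+(r))g_2}_1\leqslant C\big(\cD+\ell+\norm{S\cN}_2\big).
\]
All these terms gain a factor $\delta$ by \eqref{gain}.

There remain $g=v\cdot\nabla V$ and $g=a_+(r)g_2$. They satisfy $\norm g_2\leqslant C\eps\ell$, which suffices if $d\geqslant3$. If $d=2$, then $\norm{\nabla^2V}_2\leqslant C\ell$, and by interpolation $\norm{\nabla V}_2+\norm V_\infty\leqslant C(\eps\ell)^{1/2}$. It follows that $\norm g_1\leqslant C\eps^{3/2}\ell^{1/2}$ and $\norm{\nabla g}_2\leqslant C\eps^{1/2}\ell^{3/2}$. Therefore
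\[
\sum_j\norm{\Delta_jg}_2\leqslant C\sum_j\min\big(2^j\norm g_1,\,2^{-j}\norm{\nabla g}_2\big)\leqslant C\norm g_1^{1/2}\norm{\nabla g}_2^{1/2}\leqslant C\eps\ell .
\]
Altogether, $n\leqslant C\delta(\cD+\ell+\norm{S\cN}_2)+C\eps\ell$. Since $\norm{S\cN}_2$ is finite and at most $n$, \eqref{nest} follows for small $\delta$.

\smallskip\noindent\textbf{Step 2: energy estimates for the high frequencies.}
We test \eqref{high} with $\ov W$:
\[
\frac12\frac d{dt}\int\big(b\,\ov p^2+\rho_0\abs{\ov w}^2\big)+\int A\nabla\ov w:\nabla\ov w=\frac12\int\dpt b\;\ov p^2+\int H\cdot W\,dx-\int F:\nabla\ov w .
\]
Because the cut-off is sharp, $\int S\cN\cdot W\,dx=0$. By \eqref{bern} and \eqref{poinc}, the rest of $\int H\cdot W\,dx$ is at most
\[
C(\ell+n)\big(\norm{\chi W}_1+\eps\norm W_2\big)\leqslant C\Lambda(\ell+n)\cD .
\]
Moreover $\abs{\dpt b}\leqslant C\eps\leqslant C\delta^3$. By \eqref{nest}, the whole right-hand side is thus at most $C\Lambda\ell\cD+C\Lambda\delta\cD^2$.

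Next we test the second equation of \eqref{high} with $\dpt\ov w$:
\begin{multline*}
\int\rho_0\abs{\dpt\ov w}^2+\frac d{dt}\int\big(\tfrac12A\nabla\ov w-\ov pB+F\big):\nabla\ov w\\
=\int J\ov H_1\cdot\dpt\ov w+\int\big(\tfrac12\dpt A\,\nabla\ov w-\dpt(\ov pB)+\dpt F\big):\nabla\ov w .
\end{multline*}
The first equation gives $\norm{\dpt(\ov pB)}_2\leqslant C(\norm{\nabla w}_2+\ell+\delta\cD)$. By \eqref{sources} and \eqref{nest}, the right-hand side is at most
\[
\tfrac12\int\rho_0\abs{\dpt\ov w}^2+C\norm{\nabla w}_2^2+C\ell^2+C\delta^2\cD^2 .
\]
Similarly, $\frac d{dt}\norm F_2^2\leqslant C\ell^2+C\delta^2\cD^2$. Finally, the Eulerian form of the second equation bounds $\norm{\nabla p}_{H^{-1}}$ by $C(\norm{\dot w,\nabla w}_2+\ell+n)$. For small $\delta$ this gives $\cD\leqslant C(\norm{\dot w,\nabla w}_2+\ell)$.

For a large constant $K_1$, independent of $\delta$, define
\[
\cE:=K_1\int\big(b\,\ov p^2+\rho_0\abs{\ov w}^2+\abs F^2\big)+\int\big(\tfrac12A\nabla\ov w-\ov pB+F\big):\nabla\ov w .
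\]
This is comparable to $\norm{W,\nabla w,F}_2^2$. Hence $\cE(t_0)\leqslant C\eps_0^2$ and $0\leqslant\cE\leqslant C\delta^{-2}\cD^2+C\ell^2$. If $\Lambda\delta$ is small, the estimates above combine into
\begin{equation}\label{Eineq}
\cE'+\gamma\cE+c\,\cD^2\leqslant C\Lambda^2\ell^2,\qquad\gamma:=c\,\delta^2 .
\end{equation}

\smallskip\noindent\textbf{Step 3: closing the loop.}
We extend $\ell$, $n$ and $\cD$ by zero outside $[t_0,T]$, and we use the norm
\[
\norm g_*:=\int_\R\Big(\gamma\int_{-\infty}^te^{-\gamma(t-s)}g(s)^2\,ds\Big)^{1/2}dt .
\]
It is monotone and invariant under translations. So $\norm{k*g}_*\leqslant\norm k_*\norm g_{L^1(\R)}$. By the Cauchy--Schwarz inequality, $\norm g_{L^1(\R)}\leqslant\norm g_*$. For $0<\sigma\leqslant\gamma/4$, a direct computation gives $\norm{e^{-\sigma t}\mathbf 1_{t>0}}_*\leqslant\sqrt2/\sigma$.

Integrating \eqref{Eineq}, we find for all $t\geqslant t_0$
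\[
\int_{t_0}^te^{-\gamma(t-s)}\cD^2\,ds\leqslant Ce^{-\gamma(t-t_0)}\eps_0^2+C\Lambda^2\int_{t_0}^te^{-\gamma(t-s)}\ell^2\,ds .
\]
(For $t>T$, multiply the inequality at time $T$ by $e^{-\gamma(t-T)}$.) Therefore
\begin{equation}\label{Dstar}
\norm\cD_*\leqslant C\delta^{-1}\eps_0+C\Lambda\norm\ell_* .
\end{equation}

For $\abs\xi\leqslant1$, the symbol of $e^{-t\cL}$ is bounded by $Ce^{-c\abs\xi^2t}$. This classical fact follows from the Lyapunov function $\abs{\widehat V}^2+c\re(i\widehat r\,\xi\cdot\widehat v^*)$. By \eqref{low}, for $2^j\leqslant\delta$,
\[
\norm{\Delta_jV(t)}_2\leqslant Ce^{-c'4^j(t-t_0)}\norm{\Delta_jV(t_0)}_2+C\int_{t_0}^te^{-c'4^j(t-s)}\norm{\Delta_jS\cN}_2\,ds .
\]
Here $c'>0$ is independent of $\delta$, and so small that $c'\delta^2\leqslant\gamma/4$. We take the norm $\norm{\cdot}_*$, multiply by $2^{j(d/2+1)}$ and sum over $j$. With \eqref{t0}, \eqref{nest} and \eqref{Dstar}, we get
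\[
\norm\ell_*\leqslant C\eps_0+C\int_{t_0}^Tn\,dt\leqslant C\eps_0+C\delta\big(\norm\ell_*+\norm\cD_*\big)\leqslant C\eps_0+C\delta\Lambda\norm\ell_* .
\]
The norm $\norm\ell_*$ is finite, since $\ell$ is bounded and compactly supported. We now \emph{fix} $\delta$ such that $C\delta\Lambda\leqslant1/2$, and we let constants depend on it. Then $\norm\ell_*+\norm\cD_*\leqslant C\eps_0$. The lemma follows from \eqref{nest} and \eqref{poinc}.
\end{proof}

\subsection{Piecewise H\"older estimates}
To upgrade Lemma \ref{lemweak}, we freeze the coefficients of \eqref{high} at a time $t$ and add damping terms of lower order. Let $\widetilde b$ be the piecewise constant value of $1/\kappa$ at the equilibrium. Consider, in the time variable $s$, the autonomous system
\begin{equation}\label{damped}
\begin{cases}
\widetilde b\,\partial_sp+e^\Delta p+B(t):\nabla w=g,\\
\rho_0\partial_sw+w-\dvg\big(A(t)\nabla w-pB(t)\big)=f+\dvg F .
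\end{cases}
\end{equation}
Its form is bounded on $L^2\times H^1$, and coercive up to a multiple of the $L^2\times L^2$ norm. So it generates an analytic semigroup. We denote by $\mathcal S_t(\tau)(g,f,F)$ the pair $(p,\nabla w)$ at time $\tau$ for the homogeneous system, when the initial value of $(\widetilde bp,\rho_0w)$ is $(g,f+\dvg F)$.

\begin{lemm}\label{lemdamp}
If $\eps$ is small, there is $\gamma_1>0$ such that, for all $t\in[t_0,T]$ and $\tau>0$,
\begin{gather*}
\norm{\mathcal S_t(\tau)(g,f,F)}_\bE\leqslant Ce^{-\gamma_1\tau}\Big(\tau^{-\frac{1+\alpha}2}\big(\norm g_\bE+\norm f_{L^2\cap L^\infty}\big)+\tau^{-1-\frac\alpha2}\norm F_\bE\Big),\\
\Big\|\int_0^\tau\mathcal S_t(s)(0,0,F)\,ds\Big\|_\bE\leqslant C\big(1+\tau^{-\frac\alpha2}\big)\norm F_\bE .
\end{gather*}
\end{lemm}

\begin{proof}
Replace $\partial_s$ by $z$ in \eqref{damped}, and let $h=(1+\abs z)^{-1/2}$. We claim that for $z$ in a sector $\Omega=\{\abs{\arg(z+2\gamma_1)}\leqslant\frac\pi2+\gamma_1\}$, the resulting problem is uniquely solvable, with
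\begin{equation}\label{resdamp}
h^{-1}\norm w_{L^2\cap L^\infty}+\norm{p,\nabla w}_{\bE_h}\leqslant C\big(h^2\norm g_{\bE_h}+h\norm f_{L^2\cap L^\infty}+\norm F_{\bE_h}\big),
\end{equation}
and with the same estimate for the $L^2$ norms alone.

Let $\widetilde A$ be the piecewise constant value of $\Sigma$ at the equilibrium. By \eqref{boot} and \eqref{point}, $\norm{A(t)-\widetilde A,\,B(t)-I}_\bH\leqslant C\eps$. By a Neumann series, it is enough to prove the claim for $A=\widetilde A$ and $B=I$.

Suppose first that $\abs{\arg z}\leqslant3\pi/4$ and $\abs z\geqslant R_0$, with $R_0$ large. The operator $e^\Delta$ is bounded on $\bE_h$, uniformly in $h$. Hence $p=(z\widetilde b+e^\Delta)^{-1}(g-\dvg w)$ satisfies
\[
\norm p_{\bE_h}\leqslant Ch^2\norm{g,\nabla w}_{\bE_h}.
\]
The terms $w$ and $\nabla p$ in the second equation are then small perturbations. The claim follows from Lemma \ref{lemres}, used with $\theta=\beta$ and $\theta=\alpha$.

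Suppose next that $\re z\geqslant0$ and $\abs z\leqslant R_0$. We test with $(p^*,w^*)$ and take real parts:
\[
\norm w_{H^1}^2+\norm{e^{\Delta/2}p}_2^2\leqslant C\norm{f,F}_2\norm w_{H^1}+C\norm g_2\norm p_2 .
\]
On the other hand,
\[
\norm p_2\leqslant C\big(\norm{e^{\Delta/2}p}_2+\norm{\nabla p}_{H^{-1}}\big)\leqslant C\big(\norm{e^{\Delta/2}p}_2+\norm w_{H^1}+\norm{f,F}_2\big).
\]
Thus $\norm w_{H^1}+\norm p_2\leqslant C\norm{g,f,F}_2$. Solvability follows from the Lax--Milgram lemma for $z=1$, and from the method of continuity for the other values. Now apply Lemma \ref{lemsch} with $h=1$ and $\theta=\beta,\alpha$, after moving $e^\Delta p$ to the right-hand side. Since $\norm{e^\Delta p}_{W^{1,\infty}}\leqslant C\norm p_2$, we obtain \eqref{resdamp}.

A Neumann series in $z$ extends the estimate to a neighbourhood of this half-disc. The two regions then cover $\Omega$ if $\gamma_1$ is small, which proves the claim.

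It follows that, on $\Omega$,
\[
\norm{p,\nabla w}_\bE\leqslant C(1+\abs z)^{\frac{\alpha-1}2}\big(\norm g_\bE+\norm f_{L^2\cap L^\infty}\big)+C(1+\abs z)^{\frac\alpha2}\norm F_\bE .
\]
Integrating against $e^{\tau z}\,dz$ on $\partial\Omega$ gives the first estimate. For the second, we integrate against $e^{\tau z}\,dz/z$ and add the residue at $z=0$.
\end{proof}

\begin{lemm}\label{lemstrong}
Let $\zeta:=\norm{\ov p,\nabla\ov w}_\bE$. If $\eps$ is small, then $\int_{t_0}^T\zeta\,dt\leqslant C\eps_0$.
\end{lemm}

\begin{proof}
The integral is finite by \eqref{smoothing} and \eqref{energy}. Fix $t$. By \eqref{high}, the pair $(\ov p,\ov w)$ solves \eqref{damped} on $[t_0,t]$ with the sources
\begin{gather*}
g^t=e^\Delta\ov p+\frac{\widetilde b}bJ\ov H_0+\Big(B(t)-\frac{\widetilde b}bB\Big):\nabla\ov w,\qquad f=J\ov H_1+\ov w,\\
F^t=F+(A-A(t))\nabla\ov w-\ov p\,(B-B(t)).
\end{gather*}
We have $\norm{\widetilde b/b-1}_\bH\leqslant C\eps$, and $\norm{\ov w}_\infty\leqslant\nu\zeta+C_\nu\norm W_2$ for any $\nu>0$. With \eqref{sources}, this gives
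\[
\norm{g^t}_\bE+\norm f_{L^2\cap L^\infty}\leqslant C\varphi,\qquad\varphi:=\ell+n+C_\nu\norm W_2+(\eps+\nu)\zeta .
\]
Moreover,
\[
\norm{\dpt A,\dpt B,\ov p,\nabla\ov w}_\infty\leqslant C\eps,\qquad\norm{\dpt A,\dpt B}_\bH\leqslant C(\zeta+\ell).
\]
The product rule in $\bH$ and \eqref{sources} therefore yield
\[
\norm{F^t(s)-F(t)}_\bE\leqslant C(t-s)\varphi(s)+C\int_s^t\varphi\,d\sigma .
\]

In Duhamel's formula we write $F^t(s)=F(t)+(F^t(s)-F(t))$, and we apply Lemma \ref{lemdamp}. Let $k(\tau)=e^{-\gamma_1\tau/2}\tau^{-(1+\alpha)/2}$. Both $e^{-\gamma_1\tau}\tau^{-\alpha/2}$ and $\int_\tau^\infty e^{-\gamma_1s}s^{-1-\alpha/2}\,ds$ are bounded by $Ck(\tau)$. Using \eqref{t0} for the initial term, we obtain
\[
\zeta(t)\leqslant C\eps_0k(t-t_0)+C\big(1+(t-t_0)^{-\frac\alpha2}\big)\ell(t)+C\int_{t_0}^tk(t-s)\varphi(s)\,ds .
\]
We integrate in $t$, using $k\in L^1(0,\infty)$, the bound $\ell\leqslant C\eps_0$ and Lemma \ref{lemweak}. This gives
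\[
\int_{t_0}^T\zeta\,dt\leqslant C_\nu\eps_0+C(\eps+\nu)\int_{t_0}^T\zeta\,dt .
\]
The last term is absorbed if $\nu$ and $\eps$ are small.
\end{proof}

\subsection{Proof of Theorem \ref{thglob}}
Since $\norm{\nabla\ov u}_\bH\leqslant C(\zeta+\ell)$, Lemmas \ref{lemweak} and \ref{lemstrong} give
\begin{equation}\label{final}
\int_{t_0}^T\norm{\nabla\ov u}_\bH\,dt\leqslant C\eps_0 .
\end{equation}
With \eqref{layer}, it follows that $\norm{G-I}_\bH\leqslant C\eps_0$ on $[0,T]$. Let $\vartheta=2/(d+2)$. By \eqref{point} and \eqref{energy}, on $[t_0,T]$,
\begin{equation}\label{interp}
\norm{\ov u}_\infty\leqslant C\norm{\ov u}_2^\vartheta\norm{\nabla\ov u}_\infty^{1-\vartheta}\leqslant CL^{1-\vartheta}\eps_0 .
\end{equation}
We choose $L$ so large that these bounds and \eqref{layer} give \eqref{boot} with $\eps/2$ in place of $\eps$. We then choose $\eps_0$ so small that $\eps=L\eps_0$ meets all the smallness requirements above.

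By \eqref{class} and \eqref{smoothing}, the left-hand side of \eqref{boot} is continuous on $(0,T^*)$. By \eqref{layer}, the assumption \eqref{boot} holds for $T=T_1$. Hence \eqref{boot} and \eqref{final} hold for every $T<T^*$, and Theorem \ref{thbkm} gives $T^*=\infty$.

Estimate \eqref{final} shows that $\nabla\ov u\in L^1(t_0,\infty;\cC^\alpha_{pw})$. Together with \eqref{layer}, this is the integrability stated in the theorem. It follows that $G(t)$ and $\ov\rho(t)=\rho_0/J(t)$ converge in $\cC^\alpha_{pw}$. The limit of $X(t)-X(t,0)$ is bi-Lipschitz, because $\norm{G-I}_\infty\leqslant\eps$.

Along a sequence of times we have $\zeta+\ell\to0$, and so
\[
\norm q_\infty\leqslant\zeta+C\norm r_2^\vartheta\,\ell^{1-\vartheta}\to0 .
\]
The limit of $\ov\rho(t)$ is therefore $\widetilde\rho(c_0)$.

Finally, by \eqref{final} and the first inequality in \eqref{interp}, we can choose $s(t)\in[t-T_1/4,\,t-T_1/8]$ such that $\norm{\ov u(s(t))}_\infty\to0$ as $t\to\infty$. Proposition \ref{proploc}, applied from the time $s(t)$ with the exponent $\beta$, gives
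\[
\norm{u(t)}_\infty\leqslant C\big(\norm{\ov u(s(t))}_\infty+\norm{\ov q(s(t))}_{\beta,1}\big)\to0 .
\]
This completes the proof.\qed

\appendix
\section{Stationary H\"older estimates}\label{app}

The proof of the first lemma is the Campanato iteration for layered media; compare \cite{Dong,Zhuge,CDX}. We write $\mathbf B_r$ for a ball of radius $r$.

\begin{lemm}\label{lemsch}
Let $0<\theta\leqslant\alpha$ and $0<h\leqslant1$. Let $(X,\mu,\lambda)$ be $K$-admissible, with $K^{-1}\leqslant b\leqslant K$ and $\norm{G,\mu,\lambda,b}_{\theta,h}\leqslant K$. Let $\re z\geqslant0$ and $\abs z\leqslant K$, and let $a$ be a complex measurable function with $\abs a\leqslant Kh^{-2}$. If $(w,p)\in H^1\times L^2$ solves
\begin{equation}\label{stokes}
aw-\dvg(A\nabla w-pB)=f+\dvg F,\qquad B:\nabla w+zbp=g,
\end{equation}
then, with $C=C(K,D_0,\theta)$,
\[
h^{-1}\norm w_\infty+\norm{\nabla w,p}_{\theta,h}\leqslant C\Big(h\norm f_\infty+\norm{F,g}_{\theta,h}+h^{-d/2}\sup_{\mathbf B_h}\norm{h^{-1}w,\nabla w,p}_{L^2(\mathbf B_h)}\Big).
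\]
The same holds when $p$, $g$ and the second equation are deleted.
\end{lemm}

\begin{proof}
We treat the case with pressure. The other is obtained by deleting $p$, $g$ and the second equation throughout.

By scaling we may take $h=1$; the dilated interfaces are uniformly $\cC^{1+\alpha}$. Near a point of the interface, we compose with a volume-preserving $\cC^{1+\alpha}$ diffeomorphism $\Psi$ of $\R^d$ that flattens it. This replaces $X$ by $X\circ\Psi$ and preserves the form of \eqref{stokes}. It is thus enough to prove an interior estimate in a ball of fixed radius, in which the interface is $\{x_d=0\}$ or is absent. We write $\nabla'=(\partial_1,\dots,\partial_{d-1})$ and $\Xi=A\nabla w-pB$.

\smallskip\noindent\textbf{Step 1: two facts on the principal part.}
Let $a=0$ and $f=0$, and let the coefficients be admissible and merely measurable. For $F,g\in L^2$, problem \eqref{stokes} has a solution with $\nabla w,p\in L^2$, and every such solution satisfies
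\begin{equation}\label{L2}
\norm{\nabla w,p}_2\leqslant C\norm{F,g}_2 .
\end{equation}
To see this, change variables so that $X=\mathrm{id}$. Testing with $(w^*,p^*)$ and using \eqref{korn} gives
\[
\norm{\nabla w}_2^2\leqslant C\big(\norm F_2\norm{\nabla w}_2+\norm g_2\norm p_2\big).
\]
The identity $\Delta p=\dvg\dvg(\Sigma\nabla w+F)$ gives $\norm p_2\leqslant C\norm{\nabla w,F}_2$, and \eqref{L2} follows. Existence follows by the method of continuity from the coercive case $z=1$.

The second fact is algebraic. \emph{At each point, $(\nabla w,p)$ is a uniformly bounded linear function of $\nabla'w$, $\Xi e_d$ and $B:\nabla w+zbp$.} Indeed, let $\mathsf n=G^{-T}e_d$ and $\mathsf v=\partial_dw$. Up to terms in $\nabla'w$, the last two quantities equal
\[
J\big(\mu\abs{\mathsf n}^2\mathsf v+(\mu+\lambda)(\mathsf v\cdot\mathsf n)\mathsf n-p\,\mathsf n\big)\qquad\text{and}\qquad J\,\mathsf v\cdot\mathsf n+zbp .
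\]
The first determines the part of $\mathsf v$ orthogonal to $\mathsf n$, as well as $(2\mu+\lambda)\mathsf v\cdot\mathsf n-p$. The remaining $2\times2$ system has determinant $J+zb(2\mu+\lambda)$. Its modulus is at least $J$, because $2\mu+\lambda\geqslant\mu$ and $\re z\geqslant0$.

\smallskip\noindent\textbf{Step 2: the homogeneous problem.}
Suppose that the coefficients are admissible and constant on each side of a horizontal hyperplane. Let $(w,p)$ solve \eqref{stokes} in $\mathbf B_1$ with $a,f,F,g=0$, and put $Y=(\nabla'w,\Xi e_d)$. We claim that
\begin{equation}\label{lip}
\norm{\nabla Y}_{L^\infty(\mathbf B_{1/2})}\leqslant C\norm Y_{L^2(\mathbf B_1)}.
\end{equation}
Let $\partial$ be a horizontal difference quotient and $\omega$ a cut-off function. The pair $(\omega\,\partial w,\omega\,\partial p)$ solves the system in $\R^d$ with the right-hand sides
\[
-\dvg\big(A(\partial w\otimes\nabla\omega)\big)-(\partial\Xi)\nabla\omega\qquad\text{and}\qquad B:(\partial w\otimes\nabla\omega).
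\]
The term $(\partial\Xi)\nabla\omega$ has zero mean, since $\dvg\partial\Xi=0$. Moving $\partial$ onto the test function and using Poincar\'e's inequality, we see that it is the divergence of a field with $L^2$ norm at most $C\norm\Xi_{L^2(\mathbf B_1)}$. So \eqref{L2} bounds $\nabla'(\nabla w,p)$ in $L^2$ on a smaller ball. Iterating, we bound every horizontal derivative of $(\nabla w,p)$ in $L^2(\mathbf B_{3/4})$ by a multiple of $\norm Y_{L^2(\mathbf B_1)}$.

Now observe that
\begin{equation}\label{normal}
\partial_d\nabla'w=\nabla'\partial_dw,\qquad\partial_d(\Xi e_d)=-\sum_{j<d}\partial_j(\Xi e_j).
\end{equation}
Hence all horizontal derivatives of $Y$ are in $H^1(\mathbf B_{3/4})$. By Sobolev's embedding, applied separately in $x_d$ and in $x'$, they are bounded on $\mathbf B_{1/2}$. By the algebraic fact, $\nabla'(\nabla w,p)$ is bounded there too. Then \eqref{normal} bounds $\partial_dY$, which proves \eqref{lip}.

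\smallskip\noindent\textbf{Step 3: iteration.}
We return to \eqref{stokes} and put $Y=(\nabla'w,(\Xi+F)e_d)$. Consider concentric balls $\mathbf B_r$, $r\leqslant r_0$, and denote averages over $\mathbf B_r$ by $(\cdot)_r$. Let
\[
m(r)=\big(\abs Y^2+\abs w^2\big)_r^{1/2}+\norm f_\infty+\norm{F,g}_{\theta,1},\qquad\phi(r)=\big(\abs{Y-(Y)_r}^2+\abs{w-(w)_r}^2\big)_r^{1/2}.
\]
By the algebraic fact, the quadratic mean of $(\nabla w,p)$ on $\mathbf B_r$ is at most $Cm(r)$.

We freeze $G,\mu,\lambda,b,F,g$. If $\mathbf B_r$ meets the interface, we use their one-sided limits at a point of the intersection. Otherwise we use their values at the centre. The frozen $G$ is the gradient of the blow-up limit of $X$ at that point, so the frozen coefficients are admissible.

In $\mathbf B_r$, the pair $(w,p)$ solves the frozen system, with $a=0$ and $f=0$, up to additional sources $\dvg F'$ and $g'$. The quadratic means of $F'$ and $g'$ are at most $Cr^\theta m(r)$. Here $f-aw$ has been written as a divergence by integrating in $x_1$.

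From $(w,p)$ we subtract the solution given by Step 1 for the sources $\mathbf 1_{\mathbf B_r}(F',g')$. We then subtract the solution of the frozen system with piecewise constant $(\nabla w,p)$ whose field $Y$ is the constant $(Y)_r$; it exists by the algebraic fact. The remainder solves the homogeneous problem. Its field $Y$ differs from $Y-(Y)_r$ by at most $Cr^\theta m(r)$ in quadratic mean. By \eqref{lip}, and by Poincar\'e's inequality for $w$,
\[
\phi(\tau r)\leqslant C\tau\,\phi(r)+C_\tau r^\theta m(r)\qquad(0<\tau\leqslant1/2).
\]
Fix $\tau$ such that $C\tau\leqslant\tau^\theta/2$. Let $r_k=\tau^kr_0$ and $m_k=\max_{j\leqslant k}m(r_j)$. Iterating the last inequality, and then summing the differences of consecutive averages, we get
\[
\phi(r_k)\leqslant C\tau^{k\theta}\big(m_0+r_0^\theta m_k\big),\qquad m_k\leqslant Cm_0+C\sum_{j\leqslant k}\phi(r_j)\leqslant Cm_0+Cr_0^\theta m_k .
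\]
For a small fixed $r_0$, this gives $m_k\leqslant Cm_0$ and $\phi(r)\leqslant Cr^\theta m_0$. By Campanato's theorem, $Y$ and $w$ are bounded in $\cC^\theta$ by the right-hand side of the asserted estimate. The linear map in the algebraic fact has piecewise $\cC^\theta$ coefficients, so the same bound holds for $(\nabla w,p)$ on each side of the interface.
\end{proof}

The second lemma relates $\cC^{\alpha-1}$ to piecewise H\"older fields.

\begin{lemm}\label{lembes}
\emph{(i)} If $m\in L^2\cap\cC^{\alpha-1}$ and $0<h\leqslant1$, then $m=f+\dvg F$, with $f,F\in L^2$ and
\[
h\norm f_\infty+\norm F_{\alpha,h}\leqslant Ch^\alpha\norm m_{\cC^{\alpha-1}}.
\]
\emph{(ii)} If $\Theta\in\cC^\alpha_{pw}$ and $\dvg\Theta\in L^2$, then $\norm{\dvg\Theta}_{\cC^{\alpha-1}}\leqslant C[\Theta]_\alpha$.
\end{lemm}

\begin{proof}
(i) Take $f=e^{h^2\Delta}m$ and $F=-\int_0^{h^2}\nabla e^{s\Delta}m\,ds$. For $s\leqslant1$ and $k\leqslant2$,
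\[
\norm{\nabla^ke^{s\Delta}m}_\infty\leqslant Cs^{(\alpha-1-k)/2}\norm m_{\cC^{\alpha-1}}.
\]
This gives the bounds on $\norm f_\infty$ and $\norm F_\infty$. To bound $\abs{F(x)-F(y)}$, split the integral at $s=\abs{x-y}^2$.

(ii) Let $\mathsf n$ be the normal to $\mathcal C_0$. Testing $\dvg\Theta\in L^2$ against functions that concentrate on $\mathcal C_0$ shows that $\Theta\mathsf n$ has no jump. Fix $x\notin\mathcal C_0$, and let $x'$ be a nearest point of $\mathcal C_0$. Let $\Theta^0$ be equal to $\Theta(x)$ in the phase of $x$. In the other phase, let it be equal to the limit of $\Theta$ at $x'$ from that side. Then
\[
\abs{\Theta(y)-\Theta^0(y)}\leqslant C[\Theta]_\alpha\abs{y-x}^\alpha\qquad\text{for all }y,
\]
and hence $\abs{e^{h^2\Delta}\dvg(\Theta-\Theta^0)(x)}\leqslant Ch^{\alpha-1}[\Theta]_\alpha$.

The distribution $\dvg\Theta^0$ is a surface measure on $\mathcal C_0$. Its density is the jump of $\Theta^0\mathsf n$, which equals the jump of $(\Theta^0-\Theta)\mathsf n$. At a point $y$, this is at most $C[\Theta]_\alpha\abs{y-x}^\alpha$. Since $\mathcal C_0\cap\mathbf B_r$ has area at most $Cr^{d-1}$, we also get $\abs{e^{h^2\Delta}\dvg\Theta^0(x)}\leqslant Ch^{\alpha-1}[\Theta]_\alpha$.
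\end{proof}

\end{document}
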